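\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial orbits of interval exchanges]{Polynomial orbits of interval exchange transformations induced from rotations}
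\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every first return map of a circle rotation to a union of two or more intervals, we prove that every orbit is equidistributed along every polynomial, and along every polynomial evaluated at the primes. For a single interval, that is for 3-IETs, the same holds outside a set of points of Hausdorff dimension at most $1/2$, whatever the degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an invertible probability preserving map all of whose powers are ergodic, and let $P$ be a nonconstant integer polynomial. Bourgain \cite{B1} showed that $(T^{P(n)}x)$ is equidistributed for almost every $x$. For an irrational rotation, Weyl's theorem gives this for \emph{every} $x$, but unique ergodicity is not enough in general \cite{Pa}. Margulis \cite{Ma} and Shah \cite{Sh} asked for such everywhere results for unipotent flows. For interval exchange transformations (IETs) the natural analogue is the following.

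\begin{conj}\label{conj}
For almost every IET $T$ with irreducible permutation, every point $x$ and every nonconstant $P\in\Z[t]$, the sequences $(T^{P(n)}x)_{n\in\N}$ and $(T^{P(p)}x)_{p\ \mathrm{prime}}$ are equidistributed.
\end{conj}

Chaika and Eskin \cite{CE} proved M\"obius disjointness for almost every 3-IET by viewing it as the first return map of a rotation to an interval. We study first return maps to finite unions of intervals. We obtain the full conclusion of Conjecture~\ref{conj} for these maps as soon as there are two intervals. For one interval we obtain it up to a set of points of dimension $1/2$. We do not prove Conjecture~\ref{conj} itself: with two or more intervals our maps form a proper subfamily of the IETs with a given permutation.

\head{The maps $R$ and $T_J$, and the numbers $\alpha$, $z$ and $r$.}
Write $\T=\R/\Z$, $e(x)=e^{2\pi i x}$, and $\|x\|$ for the distance to $\Z$. Fix an irrational $\alpha$, a number $z\in(0,1)$ and an integer $r\ge1$. Let $Rx=x+\alpha$. Let $\cJ_r$ be the family of sets $J\subset\T$ of measure $z$ that are unions of $r$ arcs $[a,b)$ with disjoint closures. With the endpoints as coordinates, $\cJ_r$ is a manifold of dimension $2r-1$.

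For $J\in\cJ_r$ let $T_J$ be the first return map of $R$ to $J$. It exchanges at most $3r$ intervals. Every 3-IET that reverses the order of its intervals arises in this way with $r=1$ \cite[\S1]{CE}. Equidistribution always refers to normalized Lebesgue measure on $J$. Under the assumption below, $T_J$ is weakly mixing for almost every $J$ (Remark~\ref{rem:wm}), so it has no rotation factor to which Weyl's theorem could be applied.

\head{Renormalization.}
For $Q\ge1$ put
\[
\delta(Q)=\min\bigl\{\max(|u|/Q,\ Q\|u\alpha-v\|)\ :\ u\in\Z,\ v\in\{0,z\},\ (u,v)\ne(0,0)\bigr\}.
\]
The pair $(\alpha,z)$ defines a torus with two marked points, and $\delta(e^s)$ measures its shortest saddle connection after time $s$ of the geodesic flow (see \S\ref{sec:renorm}). Our diophantine condition says that this geodesic loses no mass to infinity.

\medskip\noindent ASSUMPTION:
\begin{equation}\tag{A}
\lim_{\rho\to0}\ \limsup_{\tau\to\infty}\ \frac1\tau\bigl|\{s\in[0,\tau]:\delta(e^s)<\rho\}\bigr|=0.
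\end{equation}

\begin{definition}\label{def:weyl}
A sequence of integers $(a_n)$ is a \emph{Weyl sequence} of order $k>0$ if $a_n=O(n^k)$ and for every $\epsilon>0$ there is $c>0$ such that, for all large $N$,
\[
\Bigl|\frac1N\sum_{n\le N}e(\theta a_n)\Bigr|\le N^{-c}\qquad\text{whenever } N^{-k+\epsilon}\le|\theta|\le N^{-\epsilon}.
\]
A set $\cA\subset\N$ is \emph{large} if $|\cA\cap[1,N]|=N^{1-o(1)}$.
\end{definition}

The primes form a large set. The sequences $\lfloor P(n)\rfloor$, for nonconstant $P\in\R[t]$, and $\lfloor n^k\rfloor$, for real $k>0$, are Weyl sequences (Appendix~\ref{app}). We can now state the main theorem.

\begin{theorem}\label{thm:main}
Suppose $(\alpha,z)$ satisfies \textup{(A)}. Let $(a_n)$ be a Weyl sequence and $\cA$ a large set. Let $\cE$ be the set of $J\in\cJ_r$ containing $0$ for which $(T_J^{a_n}0)_{n\in\cA}$ is not equidistributed. Then
\[
\dim_H\cE\le\tfrac12\dim\cJ_r=r-\tfrac12 .
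\]
\end{theorem}

The assumption is generic.

\begin{proposition}\label{prop:generic}
Almost every $(\alpha,z)$ satisfies \textup{(A)}.
\end{proposition}

A point $x\in J$ is exceptional for $T_J$ exactly when $J-x\in\cE$. So the sets $J$ that have some exceptional point lie in a smooth image of $\cE\times\T$, which has dimension at most $r+\frac12$. This is less than $2r-1$ when $r\ge2$. Take the union over all $P\in\Z[t]$ and over four choices of $\cA$: all of $\N$, the primes, and the sets where the M\"obius function $\mu$ equals $1$ and $-1$. The last two have the same positive density. We obtain the following two corollaries.

\begin{corollary}\label{cor:all}
Suppose $(\alpha,z)$ satisfies \textup{(A)} and $r\ge2$. For all $J\in\cJ_r$ outside a set of Hausdorff dimension at most $r+\frac12$, and so for almost all $J$, the following holds. For every $x\in J$, every nonconstant $P\in\Z[t]$ and every $f\in C(\T)$,
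\begin{gather*}
\lim_{N\to\infty}\frac1N\sum_{n\le N}f(T_J^{P(n)}x)=\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T_J^{P(p)}x)=\frac1z\int_Jf,\\
\lim_{N\to\infty}\frac1N\sum_{n\le N}\mu(n)f(T_J^{P(n)}x)=0 .
\end{gather*}
\end{corollary}

\begin{corollary}\label{cor:3iet}
For every 3-IET satisfying \textup{(A)}, and so for almost every 3-IET, the three limits in Corollary~\ref{cor:all} hold for all $P$ and $f$ at every point $x$ outside a set of Hausdorff dimension at most $1/2$.
\end{corollary}

\head{Moments.}
Let $S_m$ be the number of visits to $J$ among $0,\alpha,\dots,(m-1)\alpha$. The problem reduces to cancellation in $\sum_n c_ne(\xi S_{m_n})$, where $m_n\approx a_n/z$ has size $L$. We bound a very high moment of this sum with respect to $J$.

Expanding the moment produces twisted Birkhoff sums of a step cocycle whose jumps are placed by randomly chosen times $m_n$. A sparse set of times cannot be random at all scales at once, but Weyl's bound makes it random in each short block of scales separately. We show that one block gives square root cancellation except with probability smaller than any prescribed power of $L$. A union bound then replaces independence between the blocks. This is why the degree of $P$ does not affect the result.

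\head{Related work.}
M\"obius disjointness is known for almost every IET \cite{KLR}, and in logarithmic form for every IET \cite{FH}. Prime number theorems for special IETs appear in \cite{B2,FM}. Less is known at polynomially sparse times. Venkatesh \cite{Ven} treated all horocycle orbits on compact surfaces at times $n^{1+\delta}$ for small $\delta$. See \cite{FFT} for a better exponent, \cite{Au} for weakly mixing systems, and \cite{KR} for density at times $n^{2-\delta}$. Katz \cite{Katz} bounded the dimension of the exceptional set for horocycle flows at polynomial times. The closest result to Corollary~\ref{cor:all} is due to Kasprzak \cite{Kas}, who constructed very rigid weakly mixing systems in which all orbits are equidistributed along the squares. To our knowledge Corollary~\ref{cor:all} is new already for $P(n)=n^2$.

The function $S_m-mz$ behaves like a sum of digits of $m$. For the parity of the binary digit sum, equidistribution along squares and cubes is due to Mauduit and Rivat \cite{MR} and Spiegelhofer \cite{Sp}. Applying Weyl's inequality to a short block of digits goes back to Bassily and K\'atai \cite{BK}. Extracting cancellation from an isolated jump of a cocycle (Lemma~\ref{lem:jump}) is in the spirit of Veech \cite{Vee}. The count in Lemma~\ref{lem:count} resembles the counting of even covers in \cite{GKM}.

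\head{Further questions.}
\begin{question}
Is the exceptional set in Corollary~\ref{cor:3iet} empty for almost every 3-IET?
\end{question}
Our method gains half a dimension for each parameter that can be varied with $\alpha$ and $z$ fixed. Varying $z$ moves the times $a_n/z$, and for $r=1$ there is no other parameter besides the starting point.

\head{Outline.}
Section~\ref{sec:crit} reduces Theorem~\ref{thm:main} to a moment bound. Section~\ref{sec:rot} collects the consequences of (A) that we use. Section~\ref{sec:work} proves the moment bound, and Section~\ref{sec:renorm} proves Proposition~\ref{prop:generic}. Appendix~\ref{app} checks that polynomials give Weyl sequences.

\section{Equidistribution criterion}\label{sec:crit}

We assume (A) until \S\ref{sec:renorm}. Put $d=2r-1$ and $s_\kappa=(-1)^{\kappa+1}$ for $1\le\kappa\le2r$. Let
\[
Y=\Bigl\{y\in\T^{2r}:\sum_\kappa s_\kappa y_\kappa=z\Bigr\}.
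\]
This is a coset of a $d$-dimensional subtorus, and we give it its invariant probability measure. Let $\beta(x)=\frac12-\{x\}$. For $m\in\Z$ define $B_m$ by $B_0=0$ and $B_{m+1}(x)=B_m(x)+\beta(x+m\alpha)$. Then $B_m$ is right continuous, has slope $-m$, and jumps only at points $u\alpha$ with $|u|\le|m|$. Set
\[
S_m(y)=mz+\sum_\kappa s_\kappa B_m(y_\kappa).
\]
If $J=\bigcup_{i=1}^r[-y_{2i-1},-y_{2i})$ belongs to $\cJ_r$, then $y\in Y$ and
\begin{equation}\label{eq:indicator}
1_J(x)=z+\sum_\kappa s_\kappa\beta(x+y_\kappa),\qquad\text{so}\qquad S_{m+1}(y)-S_m(y)=1_J(m\alpha).
\end{equation}
We use $y$ as local coordinates on $\cJ_r$.

Let $(a_n)$ be integers with $a_n=O(n^k)$. Put $L=L(N)=C_0N^k$, where $C_0$ is so large that $|a_n|/z+1\le L/2$ for all $n\le N$.

\begin{proposition}\label{prop:crit}
Let $\vartheta>0$. Suppose that for every $\xi_0>0$ there is $D\ge1$ such that, for all large $N$,
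\begin{equation}\label{eq:crit}
\int_Y\Bigl|\frac1N\sum_{n\le N}c_n\,e\bigl(\xi S_{\lfloor a_n/z\rfloor+u}(y)\bigr)\Bigr|^Ddy\le L^{-\vartheta}
\end{equation}
for all real $\xi$ with $\|\xi\|\ge\xi_0$, all integers $|u|\le L/2$ and all $|c_n|\le1$. Then $\dim_H\cE\le d-\vartheta$ for every large set $\cA$.
\end{proposition}

The points $u\alpha$ with $|u|\le L$ cut $\T$ into arcs $[a,b)$. A \emph{cell} is a nonempty intersection of $Y$ with a product of $2r$ such arcs.

\begin{lemma}\label{lem:cells}
For large $L$, every cell has diameter at most $L^{-1+o(1)}$ and measure at least $L^{-d-o(1)}$, and each $S_m$ with $|m|\le L$ is constant on it.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:dioph} and~\ref{lem:disc} below, all the arcs have length $L^{-1+o(1)}$. On a cell, $S_m$ is a constant minus $m\sum s_\kappa y_\kappa$ in lifted coordinates, so it is constant.

After reflecting the even coordinates, a cell is, up to its boundary, a set $\{w\in\prod[0,l_\kappa]:\sum w_\kappa=\tau\}$. Modulo $1$, both $\tau$ and $\sum l_\kappa-\tau$ have the form $\pm(z-u\alpha)$ with $|u|\le2rL$. So both are at least $L^{-1-o(1)}$, by Lemma~\ref{lem:dioph}. The point $w_\kappa=\tau l_\kappa/\sum l_{\kappa'}$ of the cell is therefore at distance at least $L^{-1-o(1)}$ from the boundary of the box. This gives the bound on the measure.
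\end{proof}

Fix a smooth even function $\Theta$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Given integers $\nu$ and $H\ge5$, and $0<\eta<1/2$, define for $a\in\Z$ and $y\in Y$
\begin{multline*}
\Phi_a(y)=\sum_{|m-\lfloor a/z\rfloor|\le L^\eta}e(\nu m\alpha)\int_{1/H\le|\xi|\le1/2}\frac{1-\Theta(H\xi)}{e(\xi)-1}\,e(-\xi a)\\
\times\bigl(e(\xi S_{m+1}(y))-e(\xi S_m(y))\bigr)\,d\xi .
\end{multline*}

\begin{lemma}\label{lem:filter}
Suppose $J\in\cJ_r$ contains $0$ and has coordinates $y$. As $L\to\infty$, uniformly for $|a|\le L$,
\[
\Bigl|e(\nu T_J^a0)-\frac1z\int_Je(\nu x)\,dx-\Phi_a(y)\Bigr|\le\varrho_H+o(1).
\]
Here $\varrho_H$ depends only on $J$, $\nu$ and $H$, and tends to $0$ as $H\to\infty$.
\end{lemma}

\begin{proof}
Let $f(x)=e(\nu x)$ and $\chi(h)=H^{-1}\widehat\Theta(h/H)$. By Poisson summation, $\sum_h\chi(h)e(h\xi)=\Theta(H\xi)$ for $|\xi|\le1/2$. In particular $\sum\chi=1$. Also $\sum|\chi|\ll1$ and $\sum|\chi(h+1)-\chi(h)|\ll1/H$.

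The Birkhoff averages of $f1_J$ and $1_J$ under $R$ converge uniformly, hence so do those of $f$ under $T_J$. Replacing $f$ by its $M$-step average changes $\sum_h\chi(h)f(T_J^hx)$ by $O(M/H)$. So
\[
\varrho_H:=\sup_{x\in J}\Bigl|\sum_h\chi(h)f(T_J^hx)-\frac1z\int_Jf\Bigr|\longrightarrow0 .
\]

Let $\chi^*=1_{\{0\}}-\chi$. The map $m\mapsto S_m$ is a bijection from $\{m:m\alpha\in J\}$ to $\Z$, and $T_J^{S_m}0=m\alpha$ for these $m$. Hence
\begin{equation}\label{eq:highpass}
f(T_J^a0)-\sum_h\chi(h)f(T_J^{a+h}0)=\sum_{m\in\Z}f(m\alpha)\,(S_{m+1}-S_m)\,\chi^*(S_m-a).
\end{equation}
By Lemma~\ref{lem:disc}, $|S_m-mz|\ll(1+|m|)^{\eta/2}$. So for large $L$, the terms with $|m-\lfloor a/z\rfloor|>L^\eta$ have $|S_m-a|\ge\frac z2|m-a/z|$. Since $\chi^*$ decays rapidly, they contribute $o(1)$.

In the remaining terms insert $\chi^*(s)=\int_{-1/2}^{1/2}(1-\Theta(H\xi))e(\xi s)\,d\xi$. Since $S_{m+1}-S_m\in\{0,1\}$,
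\[
(S_{m+1}-S_m)\,e(\xi S_m)=\frac{e(\xi S_{m+1})-e(\xi S_m)}{e(\xi)-1},
\]
and these terms add up to $\Phi_a(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Fix $0<\eta'<1/2$. Given integers $\nu$, $H\ge5$ and $q\ge1$, take $D$ for $\xi_0=1/H$ and put $\eta=\eta'/D$. Let $\Psi_N$ be the average of $\Phi_{a_n}$ over $n\in\cA\cap[1,N]$. Apply Minkowski's inequality to the sum over $m$ and the integral over $\xi$, and then use \eqref{eq:crit}. This gives
\[
\int_Y|\Psi_N|^D\ll\Bigl(\frac{L^\eta N}{|\cA\cap[1,N]|}\Bigr)^DL^{-\vartheta}=L^{-\vartheta+\eta'+o(1)} .
\]
The function $\Psi_N$ is constant on cells. By Lemma~\ref{lem:cells}, the set $\{|\Psi_N|>1/q\}$ is a union of at most $L^{d-\vartheta+\eta'+o(1)}$ cells, each of diameter at most $L^{-1+o(1)}$.

Let $N_i$ be the least $N$ with $|\cA\cap[1,N]|\ge(1+1/q)^i$. Then $\sum_iL(N_i)^{-s}<\infty$ for all $s>0$. So the set of $y$ with $|\Psi_{N_i}(y)|>1/q$ for infinitely many $i$ has dimension at most $d-\vartheta+\eta'$. The same is true of the union of these sets over $\nu,H,q$.

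Suppose $0\in J$ and $y$ lies outside this union. By Lemma~\ref{lem:filter}, for large $N$ the average of $e(\nu T_J^{a_n}0)$ over $\cA\cap[1,N]$ is within $\varrho_H+O(1/q)$ of $\frac1z\int_Je(\nu x)\,dx$. Letting $H,q\to\infty$ shows that $J\notin\cE$. Finally let $\eta'\to0$.
\end{proof}

\section{Facts about rotations}\label{sec:rot}

Note that $\delta>0$ and that $s\mapsto\log\delta(e^s)$ is $1$-Lipschitz.

\begin{lemma}\label{lem:dioph}
For every $\eta>0$ we have $\|u\alpha-v\|\gg_\eta(1+|u|)^{-1-\eta}$ for all $u\in\Z$ and $v\in\{0,z\}$ with $(u,v)\ne(0,0)$.
\end{lemma}

\begin{proof}
Let $0<\eta<1$. If $\delta(e^s)<e^{-\eta s}$, then $\delta(e^{s'})<e^{-\eta s/2}$ for $s\le s'\le s+\eta s/2$. By (A) this cannot happen for arbitrarily large $s$. So $\delta(Q)\ge cQ^{-\eta}$ for all $Q\ge1$, with some $0<c\le1$. Choose $Q$ with $cQ^{1-\eta}=1+|u|$. Then $|u|/Q<\delta(Q)$, and so $\|u\alpha-v\|\ge cQ^{-1-\eta}$. As $\eta$ is arbitrary, the lemma follows.
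\end{proof}

\begin{lemma}\label{lem:disc}
Let $\eta>0$. Any $M$ consecutive points of an $R$-orbit visit any arc $I$ exactly $M|I|+O_\eta(M^\eta)$ times.
\end{lemma}

This is the standard discrepancy bound for numbers satisfying Lemma~\ref{lem:dioph} with $v=0$; see \cite[Chapter 2, Theorem 3.2]{KN}.

Given $0<\epsilon<1/10$ and an integer $\Lambda\ge16$, put
\[
X_i=\Lambda^i,\qquad\rho=\Lambda^{-\epsilon}.
\]
Call an integer $i\ge1$ a \emph{regular scale} if $\delta(Q)\ge\rho$ for all $Q\in[X_i,X_{i+2}]$.

\begin{lemma}\label{lem:regular}
For fixed $\epsilon$, the upper density of the irregular scales tends to $0$ as $\Lambda\to\infty$. If $i$ is regular, then:
\begin{enumerate}
\item[(a)] $\|u\alpha-v\|\ge\rho^4/X_i>\rho^{-1}/X_{i+1}$ whenever $|u|\le X_i/\rho$, $v\in\{0,z\}$ and $(u,v)\ne(0,0)$;
\item[(b)] in every closed time interval of length $X_{i+3}/4$, every $R$-orbit visits every open arc of length $1/X_{i+1}$.
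\end{enumerate}
\end{lemma}

\begin{proof}
If $i$ is irregular, then $\delta(e^s)<\sqrt\rho$ on a subinterval of $[\log X_i,\log X_{i+3}]$ of length $\frac\epsilon2\log\Lambda$. So the upper density of such $i$ is at most $6/\epsilon$ times that of $\{s:\delta(e^s)<\sqrt\rho\}$. Now use (A).

For (a), take $Q=X_i/\rho^3$. Then $|u|/Q<\rho\le\delta(Q)$, so $\|u\alpha-v\|\ge\rho/Q$.

For (b), let $X=X_{i+2}$. Dirichlet's theorem gives coprime $b,q$ with $1\le q\le2X/\rho$ and $|q\alpha-b|\le\rho/2X$. Since $\delta(X)\ge\rho$, we have $q\ge\rho X$. For $0\le u<q$ the point $u\alpha$ is within $1/q$ of $ub/q$. So $q$ consecutive points of an orbit meet every open arc of length $4/q$. Since $\rho\Lambda\ge8$, we have $4/q\le1/X_{i+1}$ and $q\le X_{i+3}/4$.
\end{proof}

\section{Verifying the criterion}\label{sec:work}

For an even integer $D$, a real number $\xi$ and integers $m_1,\dots,m_D$, define
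\[
K(y)=e\Bigl(\xi\sum_{b=1}^D(-1)^bS_{m_b}(y)\Bigr),\qquad y\in Y .
\]
For a probability measure $\sigma$ on $\Z$ write $\hat\sigma(\theta)=\int e(\theta m)\,d\sigma(m)$.

\begin{proposition}\label{prop:moment}
Let $0<\gamma\le\epsilon<1/10$ and $0<\xi_0\le1/2$. There is an even $D$ such that the following holds for all large $L$. Let $\|\xi\|\ge\xi_0$, and let $\sigma$ be a probability measure on $\Z\cap[-L,L]$ with
\begin{equation}\label{eq:weyl}
|\hat\sigma(\theta)|\le L^{-\gamma}\qquad\text{for }L^{-1+\epsilon}\le|\theta|\le L^{-\epsilon}.
\end{equation}
If $m_1,\dots,m_D$ are independent with law $\sigma$, then
\[
\E\Bigl|\int_YK\Bigr|\le L^{-d/2+21r\epsilon}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:moment}]
Let $\sigma$ be the law of $\lfloor a_n/z\rfloor+u$ for $n$ uniform in $\{1,\dots,N\}$. Then
\[
|\hat\sigma(\theta)|\le\Bigl|\frac1N\sum_{n\le N}e(\theta a_n/z)\Bigr|+2\pi|\theta| .
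\]
By Definition~\ref{def:weyl} with $k\epsilon/2$ in place of $\epsilon$, there is $0<\gamma\le\epsilon$ such that \eqref{eq:weyl} holds for all large $N$ and all $|u|\le L/2$. Expanding the $D$-th power shows that the left side of \eqref{eq:crit} is at most $\E|\int_YK|$. So Proposition~\ref{prop:crit} applies with $\vartheta=d/2-21r\epsilon$. Let $\epsilon\to0$.
\end{proof}

\head{Notation.}
Let $t\in\Z^{2r}$ satisfy $\sum s_\kappa t_\kappa=0$. Translation by $t\alpha$ preserves $Y$ and its measure. For integers $m,u$ we have the symmetry
\[
B_m(x+u\alpha)-B_m(x)=B_u(x+m\alpha)-B_u(x),
\]
because both sides equal $B_{m+u}(x)-B_m(x)-B_u(x)$. Since $\sum_b(-1)^b=0$, it follows that $K(y+t\alpha)=\psi_t(y)K(y)$, where
\begin{equation}\label{eq:psi}
\psi_t(y)=e\Bigl(\xi\sum_{b=1}^D(-1)^b\sum_\kappa s_\kappa B_{t_\kappa}(y_\kappa+m_b\alpha)\Bigr).
\end{equation}
In particular $\psi_{t+t'}(y)=\psi_t(y)\psi_{t'}(y+t\alpha)$. The slopes in \eqref{eq:psi} cancel. So $\psi_t$ is a product of right continuous step functions of the coordinates $y_\kappa$, with jumps only at
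\begin{equation}\label{eq:jumps}
y_\kappa=-(m_b+u)\alpha,\qquad1\le b\le D,\quad|u|\le|t_\kappa| .
\end{equation}

\head{Picking parameters.}
We make the following choices in order.
\begin{enumerate}
\item Let $p=\lceil12/(\epsilon\gamma)\rceil$.
\item Choose $\Lambda\ge16$ so that the irregular scales have upper density less than $\epsilon\gamma/3$ and $\rho^{-1}\ge\max(4pr^2,2C_1^2)$. Here $C_1=C_1(p,r)$ is the constant in the proof of Lemma~\ref{lem:count}.
\item Choose an even $D\ge8pd/c_1$, where $c_1=c_1(\Lambda,\epsilon,\xi_0)$ is the constant in Lemma~\ref{lem:main}.
\item Let $L$ be large.
\end{enumerate}
Implied constants and $o(1)$ terms may depend on $\alpha,z,r,\epsilon,\gamma,\xi_0$, and on nothing else.

Let $h$ be the largest integer with $\Lambda^h\le L^{\gamma/3}$, and put
\[
W=\Lambda^h\asymp L^{\gamma/3},\qquad Q_j=W^j=X_{jh}.
\]
At most $\epsilon h$ scales $i$ with $X_i\le L$ are irregular. Call $j$ \emph{admissible} if
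\[
L^{2\epsilon}\le Q_{j-1}\quad\text{and}\quad Q_{j+2}\le L^{1-3\epsilon}.
\]
The admissible $j$ form an interval. Their number $n_0$ is $O(1)$ and satisfies
\begin{equation}\label{eq:n0}
L^{1-7\epsilon}\le L^{1-5\epsilon}W^{-4}\le W^{n_0}\le L .
\end{equation}
For admissible $j$ let
\[
\cT_j=\Bigl\{t\in\Z^{2r}:\ \sum s_\kappa t_\kappa=0,\ \ |t_\kappa|\le Q_{j+1}\text{ and }\|t_\kappa\alpha\|\le1/Q_j\text{ for all }\kappa\Bigr\}.
\]
By Lemma~\ref{lem:disc}, $|\cT_j|\asymp W^d$. For the lower bound, choose the first $d$ coordinates freely subject to the same inequalities shrunk by a factor $d$.

The next proposition gives square root cancellation in each block of scales.

\begin{proposition}\label{prop:block}
With probability at least $1-L^{-r}$, for all admissible $j$, all $y\in Y$ and all products of arcs $I\subset\T^{2r}$,
\begin{equation}\label{eq:block}
\Bigl|\sum_{t\in\cT_j,\ t\alpha\in I}\psi_t(y)\Bigr|\le W^{d/2+12r\epsilon}.
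\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:moment} assuming Proposition~\ref{prop:block}}

Suppose $m_1,\dots,m_D$ satisfy the conclusion of Proposition~\ref{prop:block}. Let $j_0$ be the least admissible index. Put $A_{j_0}=1$, and for admissible $j$ put
\[
A_{j+1}(y)=\frac1{|\cT_j|}\sum_{t\in\cT_j}\psi_t(y)A_j(y+t\alpha).
\]
Then $KA_{j+1}$ is an average of translates of $KA_j$. So $\int_YK=\int_YKA_j$ for each $j$.

By the cocycle identity, $A_j$ is an average of functions $\psi_t$ with all $|t_\kappa|\le2Q_j$. By Lemma~\ref{lem:disc}, an arc of length $2/Q_j$ contains at most $L^{o(1)}$ of the corresponding points \eqref{eq:jumps}. So for each $y$, the cube $[-1/Q_j,1/Q_j]^{2r}$ splits into at most $L^{o(1)}$ products of arcs $I$ such that $A_j(y+t\alpha)$ is constant for $t\alpha\in I$. Applying \eqref{eq:block} to each $I$ gives
\[
\sup|A_{j+1}|\le L^{o(1)}W^{-d/2+12r\epsilon}\sup|A_j| .
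\]
Iterating $n_0$ times and using \eqref{eq:n0},
\[
\Bigl|\int_YK\Bigr|\le L^{-(1-7\epsilon)d/2+12r\epsilon+o(1)}\le L^{-d/2+20r\epsilon}.
\]
On the complementary event, which has probability at most $L^{-r}\le L^{-d/2}$, we use $|K|=1$. This proves the proposition.\qed

\subsection{The main lemma}

Fix an admissible $j$ and a point $y\in Y$. To a tuple $\vec t=(t^1,\dots,t^{2p})\in\cT_j^{2p}$ attach the function
\begin{equation}\label{eq:F}
F_{\vec t}(x)=e\Bigl(\xi\sum_{l=1}^{2p}(-1)^l\sum_\kappa s_\kappa B_{t^l_\kappa}(y_\kappa+x)\Bigr),\qquad x\in\T .
\end{equation}
It does not involve $m_1,\dots,m_D$.

\begin{lemma}\label{lem:main}
There is $0<c_1\le1$, depending only on $\Lambda,\epsilon,\xi_0$, such that $|\int_\T F_{\vec t}|\le W^{-c_1}$ for all but at most $W^{p(d+22r\epsilon)}$ tuples $\vec t$.
\end{lemma}

The function $F_{\vec t}$ solves a cohomological equation over $R$. Lemma~\ref{lem:jump} shows that its integral shrinks at each scale where some jump of that equation stands alone. Lemma~\ref{lem:count} shows that few tuples avoid this.

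Let $(w_\pi)_{\pi\in\Pi}$ be a finite family of points of $\T$. Two distinct indices $\pi,\pi'$ are \emph{linked at scale $i$} if
\[
\|w_\pi-w_{\pi'}-u\alpha\|\le1/X_{i+1}\quad\text{for some }|u|\le X_i .
\]
A scale is \emph{active} if it is regular and some index is linked to no other at that scale.

\begin{lemma}\label{lem:jump}
Let $\varsigma_\pi=\pm1$ be signs with sum $0$, let $|\zeta_0|=1$ and $\|\xi\|\ge\xi_0$, and put
\[
\phi(x)=\zeta_0\,e\Bigl(\xi\sum_\pi\varsigma_\pi\beta(x+w_\pi)\Bigr).
\]
Let $F$ be measurable with $|F|=1$ and $F(x+\alpha)=\phi(x)F(x)$ almost everywhere. If there are at least $n_1$ active scales, then
\[
\Bigl|\int_\T F\Bigr|\le(1-c)^{n_1/4},\qquad\text{where }c=\Lambda^{-3}\bigl(1-\cos(\pi\xi_0/2)\bigr).
\]
\end{lemma}

\begin{proof}
Let $G_0=F$ and $G_i(x)=X_i^{-1}\sum_{0\le u<X_i}G_{i-1}(x+u\alpha)$. The norms $\|G_i\|_\infty$ do not increase, and they are at least $|\int F|$. It is enough to prove that
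\begin{equation}\label{eq:gain}
\|G_{i+3}\|_\infty\le(1-c)\|G_{i-1}\|_\infty\qquad\text{for each active }i,
\end{equation}
since some residue class modulo $4$ contains at least $n_1/4$ active scales.

Let $\pi$ be linked to no other index at the active scale $i$. Let $I$ be the open arc of radius $1/X_{i+1}$ about $-w_\pi$. The function $\phi$ is locally constant away from the points $-w_{\pi'}$. By the choice of $\pi$ and Lemma~\ref{lem:regular}(a), $\phi$ is constant on $I+u\alpha$ for $0<|u|\le X_i$. On the two open halves of $I$ it takes two values with ratio $e(\pm\xi)$.

Take $x$ such that the equation for $F$ holds along its orbit. By Lemma~\ref{lem:regular}(b) there are integers
\[
u_-\in[X_i,\ X_i+\tfrac14X_{i+3}],\qquad u_+\in[\tfrac12X_{i+3},\ \tfrac34X_{i+3}]
\]
such that $x_-=x+u_-\alpha$ lies in the left half of $I$ and $x_+=x+u_+\alpha$ lies in the right half. The ratio $F(x_++u\alpha)/F(x_-+u\alpha)$ is constant for $-X_i\le u\le0$, and it is constant for $1\le u\le X_i+1$. The two constants differ by the factor $e(\pm\xi)$. So one of them, say $\zeta$, satisfies $|1+\zeta|\le2\cos(\pi\xi_0/2)$. Let $[u_0,u_0+X_i]$ be the corresponding range of $u$.

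Now $G_{i-1}$ is an average of translates of $F$ by $u\alpha$ with $0\le u\le X_i/2$. Hence
\[
G_{i-1}(x_++u\alpha)=\zeta\,G_{i-1}(x_-+u\alpha)\qquad\text{for }u_0\le u\le u_0+X_i/2 .
\]
The times $u_\pm+u$ form at least $X_i/2$ disjoint pairs in $[0,X_{i+3})$. Therefore
\[
\Bigl|\frac1{X_{i+3}}\sum_{0\le u<X_{i+3}}G_{i-1}(x+u\alpha)\Bigr|\le(1-c)\|G_{i-1}\|_\infty
\]
for almost every $x$. The averaging operators commute, so $G_{i+3}$ is a further average of the function on the left. This gives \eqref{eq:gain}.
\end{proof}

\begin{remark}\label{rem:wm}
Lemma~\ref{lem:jump} also gives the weak mixing claimed in the introduction. An eigenfunction of $T_J$ with eigenvalue $e(\xi)\ne1$ extends to a unimodular solution of $F(x+\alpha)=e(\xi1_J(x))F(x)$. By \eqref{eq:indicator}, the lemma applies to every $e(\nu x)F(x)$, with $w_\kappa=y_\kappa$. If there are infinitely many active scales, all Fourier coefficients of $F$ vanish, which is impossible. For $r=1$ every regular scale is active. For $r\ge2$, the first index is linked to another at a given scale for a set of $y$ of measure $O(r/\Lambda)$. Now apply Fatou's lemma and let $\Lambda\to\infty$.
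\end{remark}

We return to the tuples $\vec t$. Let $\Pi$ be the set of the $4pr$ pairs $(l,\kappa)$, and put
\[
w_{l,\kappa}=y_\kappa+t^l_\kappa\alpha .
\]
Let $v_{l,\kappa}\in[-1/Q_j,1/Q_j]$ be the real number representing $t^l_\kappa\alpha$. For each $l$, the sum $\sum_\kappa s_\kappa v_{l,\kappa}$ is an integer of absolute value less than $1$. So $v$ lies in the space
\[
V=\Bigl\{v\in\R^\Pi:\sum_\kappa s_\kappa v_{l,\kappa}=0\text{ for every }l\Bigr\},\qquad\dim V=2pd .
\]

\begin{lemma}\label{lem:count}
At most $W^{p(d+22r\epsilon)}$ tuples $\vec t\in\cT_j^{2p}$ have fewer than $\epsilon h$ active scales $i$ in the range $jh\le i<(j+1)h$.
\end{lemma}

\begin{proof}
Call a scale \emph{quiet} if it is regular and not active. Each tuple in question has at least $(1-2\epsilon)h$ quiet scales in the range. Fix the set of these scales, which can be done in at most $2^h$ ways. Let $Z\subset V$ be the set of vectors $v$ of the corresponding tuples. Let $N_i$ be the least number of cubes of side $1/X_i$ that cover $Z$.

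We write $C_1$ for a sufficiently large constant depending only on $p$ and $r$. Then $N_{jh}\le C_1$, and $N_{i+1}\le C_1\Lambda^{2pd}N_i$ for all $i$, since $Z\subset V$. We claim that
\begin{equation}\label{eq:quiet}
N_{i+1}\le C_1\rho^{-16pr}\Lambda^{pd}N_i\qquad\text{if $i$ is quiet.}
\end{equation}

At a quiet scale every $\pi\in\Pi$ is linked to some $\pi^*\ne\pi$. There are $O_{p,r}(1)$ possible maps $\pi\mapsto\pi^*$. Fix one that occurs, and consider the graph with edges $\{\pi,\pi^*\}$. Each component has at least two vertices. Let $M$ be the matrix with a row for each $l$, a column for each component $\mathcal C$, and entries
\[
M_{l,\mathcal C}=\sum_{\kappa:\,(l,\kappa)\in\mathcal C}s_\kappa .
\]

No row of $M$ vanishes. If row $l$ did, the vertices $(l,\kappa)$ could be matched in $r$ pairs of opposite signs, each pair joined by a path of at most $4pr$ links. Then $z=\sum_\kappa s_\kappa w_{l,\kappa}$ would be within $4pr^2/X_{i+1}$ of some $u\alpha$ with $|u|\le4pr^2X_i$. Since $4pr^2\le\rho^{-1}$, this contradicts Lemma~\ref{lem:regular}(a).

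Choose columns of $M$ that form a basis of its column space. Every row has a nonzero entry in a chosen column. So the chosen components contain at least $2p$ vertices, and the number of other components is at most $\frac12(4pr-2p)=pd$. Hence the space $V'\cong\ker M$ of vectors in $V$ that are constant on components has dimension at most $pd$.

Now restrict $v$ to a cube of side $1/X_i$. For $\pi=(l,\kappa)$ and $\pi^*=(l^*,\kappa^*)$, the number $v_\pi-v_{\pi^*}$ lies in a fixed interval of length $2/X_i$. It also lies within $1/X_{i+1}$ of a point of
\[
\{u\alpha-y_\kappa+y_{\kappa^*}:|u|\le X_i\}+\Z .
\]
This set is $\rho^4/X_i$-separated, by Lemma~\ref{lem:regular}(a). So there are at most $5\rho^{-4}$ possibilities for that point. Fix it for each of the $4pr$ indices $\pi$. Any two of the remaining vectors $v$ then differ by a vector within $O_{p,r}(1/X_{i+1})$ of $V'$. They are therefore covered by $O_{p,r}(\Lambda^{pd})$ cubes of side $1/X_{i+1}$. This proves \eqref{eq:quiet}.

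Multiplying over the $h$ scales, and using $d\le2r$,
\[
N_{(j+1)h}\le C_1^{h+1}\,W^{16pr\epsilon}\,W^{pd+2\epsilon pd}\le C_1^{h+1}W^{p(d+20r\epsilon)} .
\]
By Lemma~\ref{lem:disc}, a cube of side $1/Q_{j+1}$ accounts for at most $L^{o(1)}$ tuples. By the choice of $\Lambda$ we have $2^hC_1^{h+1}\le W^\epsilon$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We have $B_u(x+\alpha)-B_u(x)=\beta(x+u\alpha)-\beta(x)$. Hence
\begin{equation}\label{eq:cohom}
\frac{F_{\vec t}(x+\alpha)}{F_{\vec t}(x)}=e\Bigl(\xi\sum_{l,\kappa}(-1)^ls_\kappa\bigl(\beta(x+w_{l,\kappa})-\beta(x+y_\kappa)\bigr)\Bigr).
\end{equation}
The terms $\beta(x+y_\kappa)$ cancel in the sum over $l$, so Lemma~\ref{lem:jump} applies. Outside the tuples counted in Lemma~\ref{lem:count}, it gives $|\int F_{\vec t}|\le(1-c)^{\epsilon h/4}$. Since $W=\Lambda^h$, this is at most $W^{-c_1}$ for a suitable $c_1$.
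\end{proof}

\subsection{Proof of Proposition~\ref{prop:block} from Lemma~\ref{lem:main}}

The function $F_{\vec t}$ sees only one block of scales, so the sparse measure $\sigma$ integrates it correctly. This is the only use of \eqref{eq:weyl}.

\begin{lemma}\label{lem:sample}
For every admissible $j$, every $y\in Y$ and every $\vec t\in\cT_j^{2p}$,
\[
\int F_{\vec t}(m\alpha)\,d\sigma(m)=\int_\T F_{\vec t}+O(1/W).
\]
\end{lemma}

\begin{proof}
Write $F=F_{\vec t}$. It has two properties.

First, the slopes in \eqref{eq:F} cancel, so $F$ is a step function with $O(Q_{j+1})$ jumps.

Second, $F(x+\alpha)=F(x)$ whenever $\|x+y_\kappa\|>1/Q_j$ for all $\kappa$. Indeed, in that case $\beta(x+w_{l,\kappa})-\beta(x+y_\kappa)=-v_{l,\kappa}$ in \eqref{eq:cohom}, and $v\in V$.

For $a\in\{1,2,4\}$ let
\[
U_a=\{u\alpha+s:\ u\in\Z,\ |u|\le aQ_{j-1},\ |s|\le a/Q_{j+2}\},
\]
and let $E_a$ be the set of $x$ such that $F$ is not constant on $x+U_a$. Then $E_2+U_2\subset E_4$. The two properties give
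\[
|E_4|\ll Q_{j+1}/Q_{j+2}+Q_{j-1}/Q_j\ll1/W .
\]

Let $\omega$ be the uniform probability density on $U_1$. By Lemma~\ref{lem:dioph} the arcs making up $U_1$ are disjoint. So $\|\omega\|_2\le W^{3/2}$, and for $\nu\ne0$
\[
|\hat\omega(\nu)|\le\min\Bigl(1,\ \frac1{Q_{j-1}\|\nu\alpha\|},\ \frac{Q_{j+2}}{|\nu|}\Bigr).
\]
We claim that $|\hat\sigma(\nu\alpha)\hat\omega(\nu)|\le L^{-\gamma}$ for all $\nu\ne0$.
\begin{itemize}
\item If $\|\nu\alpha\|>L^{-\epsilon}$, then $|\hat\omega(\nu)|\le L^{-\epsilon}$, because $Q_{j-1}\ge L^{2\epsilon}$.
\item If $\|\nu\alpha\|<L^{-1+\epsilon}$, then $|\nu|\ge L^{1-2\epsilon}$ by Lemma~\ref{lem:dioph}. Again $|\hat\omega(\nu)|\le L^{-\epsilon}$, because $Q_{j+2}\le L^{1-3\epsilon}$.
\item Otherwise \eqref{eq:weyl} applies.
\end{itemize}

Let $\sigma'$ be the law of $m\alpha$ and put $\tilde\sigma=\sigma'*\omega*\omega$. By the claim and Parseval's identity,
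\[
\|\tilde\sigma-1\|_2\le L^{-\gamma}\|\omega\|_2\le1/W .
\]
Since $\omega*\omega$ is supported in $U_2$,
\[
\Bigl|\int F\,d\sigma'-\int F\tilde\sigma\Bigr|\le2\sigma'(E_2)\le2\int_{E_4}\tilde\sigma\le2|E_4|+2/W .
\]
Finally $|\int F\tilde\sigma-\int F|\le1/W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Fix an admissible $j$, a point $y\in Y$ and a subset $\mathcal S\subset\cT_j$. Comparing \eqref{eq:psi} with \eqref{eq:F}, we see that
\[
\prod_{l=1}^{2p}\psi_{t^l}(y)^{(-1)^l}=\prod_{b=1}^DF_{\vec t}(m_b\alpha)^{(-1)^b}.
\]
Since the $m_b$ are independent,
\[
\E\Bigl|\sum_{t\in\mathcal S}\psi_t(y)\Bigr|^{2p}=\sum_{\vec t\in\mathcal S^{2p}}\Bigl|\int F_{\vec t}(m\alpha)\,d\sigma(m)\Bigr|^D .
\]
There are at most $W^{4pd}$ terms, each at most $1$. By Lemmas~\ref{lem:main} and~\ref{lem:sample}, all but $W^{p(d+22r\epsilon)}$ of them are at most $W^{-c_1D/2}\le W^{-4pd}$. So the sum is at most $2W^{p(d+22r\epsilon)}$. By Markov's inequality and the choice of $p$,
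\[
\mathbb P\Bigl(\Bigl|\sum_{t\in\mathcal S}\psi_t(y)\Bigr|>W^{d/2+12r\epsilon}\Bigr)\le2W^{-2pr\epsilon}\ll L^{-8r}.
\]

It remains to take a union bound. There are $O(1)$ admissible $j$. For each, there are $O(L^{4r})$ distinct sets $\{t\in\cT_j:t\alpha\in I\}$. By \eqref{eq:jumps}, whatever the $m_b$ are, the functions $\psi_t$ with $t\in\cT_j$ jump only where some $y_\kappa$ equals $u\alpha$ with $|u|\le2L$. So it suffices to test $O(L^{2r})$ points $y\in Y$, chosen in advance. The total probability of failure is $O(L^{-2r})$, which is at most $L^{-r}$ for large $L$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Renormalization}\label{sec:renorm}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $\mathcal M$ be the space of pairs $(\Gamma,v)$, where $\Gamma\subset\R^2$ is a unimodular lattice and $v\in\R^2/\Gamma$. These are the tori with two marked points $0$ and $v$. The flow $g_s=\operatorname{diag}(e^s,e^{-s})$ is ergodic for the Haar probability measure on $\mathcal M$.

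Let $\ell(\Gamma,v)$ be the least sup norm of a vector in $(\Gamma\setminus\{0\})\cup(\Gamma-v)$. It is positive almost everywhere. By Birkhoff's theorem, almost every $X\in\mathcal M$ satisfies
\begin{equation}\label{eq:noescape}
\lim_{\rho\to0}\ \limsup_{\tau\to\infty}\ \frac1\tau\bigl|\{s\in[0,\tau]:\ell(g_sX)<\rho\}\bigr|=0 .
\end{equation}

Applying a lower triangular matrix to $X$ changes $\ell(g_sX)$ by a factor that is bounded for $s\ge0$. Translating $v$ vertically changes it by $O(e^{-s})$. Neither operation affects \eqref{eq:noescape}. Applied to the points
\[
X_{\alpha,z}=\bigl(\{(u\alpha+b,u):u,b\in\Z\},\ (z,0)\bigr),
\]
these three parameters together with $\alpha$ and $z$ give local coordinates on $\mathcal M$. By Fubini's theorem, $X_{\alpha,z}$ satisfies \eqref{eq:noescape} for almost every $(\alpha,z)$. Since $\delta(e^s)\ge\ell(g_sX_{\alpha,z})$, this implies (A).
\end{proof}

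\appendix
\section{Polynomials give Weyl sequences}\label{app}

\begin{lemma}
Let $\varphi$ be a real polynomial of degree $k\ge1$, or let $\varphi(t)=t^k$ with $k>0$ not an integer. Then $\lfloor\varphi(n)\rfloor$ is a Weyl sequence of order $k$.
\end{lemma}

\begin{proof}
We use van der Corput's estimate \cite[Theorems 5.9 and 5.13]{Ti}. If $j\ge2$ and $|f^{(j)}|\asymp\lambda$ on an interval $I$ of length at most $M$, with $M\ge1$, then
\begin{equation}\label{eq:vdc}
\sum_{n\in I}e(f(n))\ll1+M\lambda^{1/(2^j-2)}+M^{1-2^{2-j}}\lambda^{-1/(2^j-2)} .
\end{equation}
For $M^{-2+\epsilon/2}\le\lambda\le M^{-\epsilon/2}$, the right side is $O(M^{1-\epsilon/2^{j+1}})$.

We may assume $\epsilon<\min(1,k)$. Let $N^{-k+\epsilon}\le|\theta|\le N^{-\epsilon}$. Removing the integer part changes the average of $e(\theta\lfloor\varphi(n)\rfloor)$ by $O(N^{-\epsilon})$. If $k=1$, what remains is a geometric series, and its average is $O(N^{-\epsilon})$.

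Otherwise discard the terms with $n\le N^{1-\epsilon/2k}$, and split the rest into ranges $M<n\le\min(2M,N)$. On such a range, $|\theta\varphi^{(j)}|\asymp\lambda_j:=|\theta|M^{k-j}$ for $2\le j\le\max(2,\lceil k\rceil)$. Take the least such $j$ with $\lambda_j\le M^{-\epsilon/2}$. It exists because $|\theta|\le N^{-\epsilon}$. If $j=2$, then $\lambda_j\ge N^{\epsilon/2}M^{-2}$. If $j>2$, then $\lambda_j\ge M^{-1-\epsilon/2}$. In both cases \eqref{eq:vdc} gives a power saving.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Au} M. Auer, \emph{Weak mixing and sparse equidistribution}, arXiv:2408.15238.
\bibitem{BK} N. L. Bassily and I. K\'atai, \emph{Distribution of the values of $q$-additive functions on polynomial sequences}, Acta Math. Hungar. 68 (1995).
\bibitem{B1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{B2} J. Bourgain, \emph{On the correlation of the Moebius function with rank-one systems}, J. Anal. Math. 120 (2013).
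\bibitem{CE} J. Chaika and A. Eskin, \emph{M\"obius disjointness for interval exchange transformations on three intervals}, J. Mod. Dyn. 14 (2019); arXiv:1606.02357.
\bibitem{FM} S. Ferenczi and C. Mauduit, \emph{On Sarnak's conjecture and Veech's question for interval exchanges}, J. Anal. Math. 134 (2018).
\bibitem{FFT} L. Flaminio, G. Forni and J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, Geom. Funct. Anal. 26 (2016).
\bibitem{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).
\bibitem{GKM} V. Guruswami, P. Kothari and P. Manohar, \emph{Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random}, STOC 2022.
\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, \emph{Rigidity in dynamics and M\"obius disjointness}, Fund. Math. 255 (2021).
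\bibitem{KR} A. Kanigowski and M. Radziwi\l\l, \emph{Density of orbits of horocycle flows at sub-quadratic polynomial times}, arXiv:2510.21964.
\bibitem{Kas} K. Kasprzak, \emph{Equidistribution of orbits at polynomial times in rigid dynamical systems}, arXiv:2501.05538.
\bibitem{Katz} A. Katz, \emph{On mixing and sparse ergodic theorems}, arXiv:1612.01146.
\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, 1974.
\bibitem{Ma} G. Margulis, \emph{Problems and conjectures in rigidity theory}, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.
\bibitem{MR} C. Mauduit and J. Rivat, \emph{La somme des chiffres des carr\'es}, Acta Math. 203 (2009).
\bibitem{Pa} R. Pavlov, \emph{Some counterexamples in topological dynamics}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Sh} N. Shah, \emph{Limit distributions of polynomial trajectories on homogeneous spaces}, Duke Math. J. 75 (1994).
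\bibitem{Sp} L. Spiegelhofer, \emph{Thue--Morse along the sequence of cubes}, preprint, 2023.
\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford, 1986.
\bibitem{Vee} W. A. Veech, \emph{Strict ergodicity in zero dimensional dynamical systems and the Kronecker--Weyl theorem mod 2}, Trans. Amer. Math. Soc. 140 (1969).
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\end{thebibliography}

\end{document}
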